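\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\renewcommand{\labelenumi}{(\alph{enumi})}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cc}{\mathfrak c}
\newcommand{\en}{\mathsf e}
\newcommand{\Fuk}{\operatorname{Fuk}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Int}{\operatorname{Int}}
\newcommand{\Mas}{\operatorname{Mas}}

\begin{document}

\title{The open quantum Kirwan map without positivity of the quotient}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a free symplectic quotient of a Hamiltonian manifold $V$, and let $L\subset X$ be a closed spin Lagrangian. By counting affine vortices over the half plane we construct a unital $A_\infty$ isomorphism from the quasimap Fukaya algebra of $L$ to a bulk deformation of its Fukaya algebra. The bulk cocycle counts affine vortices over the plane and does not depend on $L$. We assume that $V$ is compact or convex and that its nonconstant holomorphic spheres, if any, have Chern number at least two. This removes the semi-Fano, K\"ahler and rationality hypotheses from a theorem of Woodward and Xu. Transversality comes from multivalued almost complex structures which depend on the energy distribution of the solution.
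\end{abstract}

\maketitle

\section{Introduction}

A symplectic quotient $X=V/\!\!/K$ carries two curve counting theories. One counts holomorphic curves in $X$, and the other counts objects in $V$ modulo $K$. Gaio and Salamon \cite{GS} found that the two differ by the contributions of \emph{affine vortices}, the finite energy solutions of the vortex equation on the plane. This correction is the quantum Kirwan map. It was studied analytically by Ziltener \cite{Zil}, constructed in algebraic geometry by Woodward \cite{Wo2}, and constructed for equivariantly monotone contractible $V$ by Xu \cite{Xu2}.

For a Lagrangian $L\subset X$, Woodward \cite{Wo1} introduced the quasimap Fukaya algebra, which counts disks in $V$ modulo $K$. He predicted that vortices over the half plane relate it to a bulk deformation of the Fukaya algebra of $L$; see \cite[Conjecture 1.1]{WaX} for a precise form. Woodward and Xu \cite[Theorem 1.4]{WX} constructed such a morphism when $V$ is a polarized K\"ahler manifold, the quotient is semi-Fano in a strong sense, and $L$ is rational. To our knowledge this has remained the most general construction. Here we construct the morphism without any of these assumptions.

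\subsection{Main results}

Let $K$ be a compact connected Lie group acting on a symplectic manifold $(V,\omega)$ with moment map $\mu$. Let $J_V$ be an invariant compatible almost complex structure.

\begin{defn}\label{hyp}
We consider the following conditions.
\begin{itemize}
\item[(H1)] The map $\mu$ is proper and $K$ acts freely on $\mu^{-1}(0)$.
\item[(H2)] $V$ is compact, or convex at infinity in the sense of \cite[Section 2.5]{CGMS}.
\item[(H3)] Every nonconstant $J_V$-holomorphic sphere in $V$ has Chern number at least $2$.
\end{itemize}
\end{defn}

All three are among the assumptions of \cite{WX} or follow from them. Condition (H3) is vacuous for aspherical $V$, and it places no restriction on the Chern numbers of vortices or of spheres in $X=\mu^{-1}(0)/K$.

Let $\Lambda_0$ be the ring of series $\sum a_iq^{E_i}$ with $a_i\in\C$ and real $0\le E_i\to\infty$, and let $\Lambda_+$ be its maximal ideal. We write $CM^*$ for Morse cochains.

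\begin{thm}\label{main}
Assume {\rm(H1)--(H3)}. The count of affine vortices over $\C$ defines an even cocycle $\cc\in CM^*(X;\Lambda_+)$ with the following property. Let $L\subset X$ be any closed connected oriented spin Lagrangian with a rank one local system. Then there are, on $CM^*(L;\Lambda_0)$,
\begin{enumerate}
\item a curved $A_\infty$ algebra $\Fuk^0(L)$, which counts disks in $V$ modulo $K$;
\item a curved $A_\infty$ algebra $\Fuk(L;\cc)$, which counts disks in $X$ with interior insertions of $\cc$;
\item an $A_\infty$ morphism $\kappa:\Fuk^0(L)\to\Fuk(L;\cc)$, which counts affine vortices over the half plane.
\end{enumerate}
The morphism $\kappa$ is the identity modulo $\Lambda_+$, and hence an isomorphism. The two algebras extend to strictly unital algebras on $CM^*(L;\Lambda_0)\oplus\Lambda_0\mathbf e\oplus\Lambda_0\mathbf p$, where $|\mathbf e|=0$ and $|\mathbf p|=-1$, and $\kappa$ extends to a strictly unital morphism.
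\end{thm}

Compared with \cite[Theorem 1.4]{WX}, the theorem drops
\begin{itemize}
\item the semi-Fano conditions (S1)--(S4), and the requirement that $L$ avoid a divisor containing the curves of Chern number zero;
\item the integrability of $J_V$, the linearization of the action, and the condition (T2) on the unstable locus;
\item the rationality of $\omega$ and the rationality conditions (L1), (L2) on $L$.
\end{itemize}
It also sharpens the conclusion. The target algebra in \cite{WX} counts disks with vortices attached, and is identified with a bulk deformation only formally \cite[Remark 7.8]{WX}. Our target is obtained by substituting one cocycle into operations defined on $(X,L)$, and that cocycle serves for all $L$.

Let $MC$ denote the set of weakly bounding cochains of a strictly unital algebra, and $W:MC\to\Lambda_+$ its potential.

\begin{cor}\label{corMC}
The map $b\mapsto\underline\kappa(b)=\sum_k\kappa_k(b,\dots,b)$ is a bijection from $MC(\Fuk^0(L))$ to $MC(\Fuk(L;\cc))$ which preserves the potentials. The quasimap Floer cohomology of $(L,b)$ is isomorphic to the Floer cohomology of $(L,\underline\kappa(b))$ with bulk $\cc$.
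\end{cor}

Let $L_V\subset\mu^{-1}(0)$ be the preimage of $L$.

\begin{cor}\label{corP}
If every nonconstant $J_V$-holomorphic disk in $(V,L_V)$ has positive Maslov index, then $\Fuk^0(L)$ and $\Fuk(L;\cc)$ are weakly unobstructed.
\end{cor}

\subsection{Examples}

A unitary representation with proper moment map is convex at infinity \cite{CGS} and contains no spheres. So the theorem applies to every free compact quotient of such a representation, and to every closed spin Lagrangian in it. This includes all compact toric manifolds with arbitrary toric symplectic forms. The Hirzebruch surfaces $F_a$ with $a\ge3$ are the simplest ones not covered by \cite{WX}, since they contain a sphere of Chern number $2-a$. Non-K\"ahler examples arise from $V=M\times\C^N$, with $M$ closed and symplectically aspherical.

\subsection{Further remarks}

Floer theory in $V$ and in $X$ can also be compared through the Lagrangian correspondence $\mu^{-1}(0)$, following an idea of Fukaya. Lau--Leung--Li \cite{LLL} use it to relate equivariant disk potentials to those of the quotient. Xiao \cite{Xiao} shows that the correspondence is unobstructed after a bulk deformation, assuming the existence of equivariant Kuranishi structures. Kim \cite{Kim} compares disk potentials directly under positivity assumptions. These works do not count vortices.

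The restrictions in \cite{WX} come from the stabilizing divisors of Cieliebak--Mohnke \cite{CM}. These require a polarization, and they may contain vortices which cannot then be perturbed. We use no divisors. Instead we detect the position and size of each nonconstant component by finitely many integrals of its energy density, and we attach the perturbation to the coordinates so obtained. Fixing coordinates by such integrals is an old device in bubbling analysis; see Parker--Wolfson \cite{PW}. We also use multivalued perturbations as in Fukaya--Ono \cite{FO} and Salamon \cite{Sal}, treed disks as in \cite{BC,CW}, scaled trees as in \cite{MW,WX}, and bulk deformations as in \cite{FOOO}.

We take from the literature the three analytic results on which \cite{WX} rests: the Fredholm theory, the compactness theorem, and gluing in codimension one. They are stated in Section \ref{analysis}. We also keep the orientation and sign conventions of \cite{WX}.

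We do not remove (H3). A sphere in $V$ can have a stabilizer of positive dimension, and invariant almost complex structures cannot in general make it regular. We also do not address the other assertions of \cite[Conjecture 1.1]{WaX}, namely the uniqueness of $\kappa$ up to homotopy and the identity between correlation functions. Nor do we compare our counts with those of other regularization methods.

Sections \ref{s2} and \ref{s3} describe the objects to be counted. Section \ref{s4} constructs the perturbations, and Sections \ref{s5} and \ref{s6} prove compactness and transversality. Section \ref{s7} constructs the algebras and the morphism. The appendix treats units and proves the corollaries.

\section{Symplectic vortices}\label{s2}

\subsection{Almost complex structures}

Fix a relatively compact invariant neighborhood $U$ of $\mu^{-1}(0)$ on which $K$ acts freely. Let $\mathcal Y$ be the space of smooth invariant symmetric endomorphisms of $TV$ which anticommute with $J_V$ and vanish outside $U$. For every $Y\in\mathcal Y$, however large, $J_V\exp Y$ is an invariant compatible almost complex structure.

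Define $\mathcal Y_X$ likewise for $X$ and its induced structure $J_X$. Fix a continuous linear map $\iota:\mathcal Y_X\to\mathcal Y$ such that, along $\mu^{-1}(0)$, the endomorphism $\iota\bar Y$ is the horizontal lift of $\bar Y$ and vanishes on the orbit directions. Then $J_V\exp\iota\bar Y$ induces $J_X\exp\bar Y$. We call such structures \emph{split}.

We consider only solutions with relatively compact image. By (H2) and the maximum principle they all lie in one compact subset of $V$ \cite{CGMS}.

\subsection{Components}

A \emph{component} has a domain $\Sigma\in\{\C,\HH\}$, where $\HH$ is the closed upper half plane, and a \emph{scale} $\sigma\in\{0,1,\infty\}$. It is
\begin{itemize}
\item a $K$-orbit of holomorphic maps $u:\Sigma\to V$, if $\sigma=0$;
\item a gauge class of solutions of $\bar\partial_Au=0$, $*F_A+\mu(u)=0$, if $\sigma=1$;
\item a holomorphic map $u:\Sigma\to X$, if $\sigma=\infty$.
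\end{itemize}
The energy is finite and the boundary lies on $L_V$ or $L$. The almost complex structure may depend on $z\in\Sigma$, but is unperturbed outside a compact subset of the interior. Components of type $(\HH,0)$ are \emph{quasidisks}, and those of type $(\C,0)$ are \emph{upstairs spheres}. The reparametrization group $G(\Sigma,\sigma)$ consists of the affine automorphisms $z\mapsto az+b$ of $\Sigma$, with $a=1$ if $\sigma=1$.

The \emph{energy form} $\en$ is the pullback of the equivariant symplectic form. It does not involve the almost complex structure, and on solutions it equals the energy density. By energy quantization \cite{Zil,WaX} we can choose $\hbar_\C\ge\hbar_\HH>0$ such that every nonconstant unperturbed component with domain $\Sigma$ has energy at least $2\hbar_\Sigma$. The constant $\hbar_\C$ does not depend on $L$.

\subsection{Analytic results}\label{analysis}

By a \emph{stable object} we mean a marked stable quasidisk, stable disk in $X$, or stable affine vortex over $\HH$ or $\C$; see \cite[Section 2]{Xu1} and \cite[Section 5]{WX}. Each is a rooted tree of components, every component being attached to its parent at $\infty$. In a stable affine vortex, each path from the root to a leaf or marking runs through components of scale $\infty$, then exactly one of scale $1$, then components of scale $0$.

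\begin{thm}[Local model; \cite{MS}, \cite{VX}, {\cite[Theorem 2.4, Section 2.7]{WX}}]\label{fred}
Fix the almost complex structure, a type other than $(\C,0)$, and a class $B$. The corresponding components are the zeros of a smooth Fredholm section over a separable Banach manifold of gauge classes of $W^{1,p}_{\rm loc}$ maps, $p>2$. Evaluation at $\infty$ and at boundary points is smooth. The index is $\dim X+2c_1(B)$ over $\C$ and $\dim L+\Mas(B)$ over $\HH$. Constant components are regular. The determinant lines are oriented, over $\HH$ by means of the spin structure.
\end{thm}

\begin{thm}[Compactness; \cite{Zil}, \cite{WaX}, {\cite[Theorem 5.7]{WX}}]\label{cpt}
Consider a sequence of stable objects of bounded energy whose marked domains are stable and converge. Suppose that the almost complex structures converge smoothly on the components of the limit domain, and are unperturbed near its nodes and its boundary. Then a subsequence Gromov converges to a stable object for the limiting structure.
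\end{thm}

Gromov convergence provides affine reparametrizations $\psi_{i,\alpha}$ for each component $\alpha$ of the limit. After applying them, the maps to $V/K$ converge locally uniformly away from the nodes. Energy is lower semicontinuous on open sets and none is lost. So on the interior of $\alpha$ we have weak convergence of measures
\begin{equation}\label{weak}
\psi_{i,\alpha}^*\en_i\ \longrightarrow\ \en_\alpha+\sum_pE_p\,\delta_p ,
\end{equation}
where $E_p$ is the energy beyond the node $p$.

Call a stable object \emph{simple} if it consists of two disks, or of a vortex over $\HH$ and one quasidisk, or of one disk in $X$ with vortices attached to it.

\begin{thm}[Gluing; \cite{Xu1}, {\cite[Lemmas 6.14, 6.15]{WX}}]\label{glue}
Let $x$ be a simple object with stable marked domain, possibly accompanied by other components which are not glued. Let the almost complex structure depend smoothly on the point of the marked domain and on finitely many parameters. Assume that it is unperturbed near nodes, markings and boundary, and split on components in $X$. Impose finitely many smooth equations on the parameters, the moduli of the domain and the values at the markings.

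If $x$ is regular and rigid in its stratum, then the nearby glued solutions form one arc of regular solutions ending at $x$. It induces at $x$ the orientation opposite to that of the arc obtained by inserting short gradient segments at the nodes.
\end{thm}

For the first two kinds of simple object this is the gluing of a disk bubble. For the third it is Xu's theorem. That theorem is stated in \cite{Xu1} without constraints, and is applied with parameters and constraints at the markings in \cite{WX}. We use the latter form, in which the constraints add a finite-dimensional block to the implicit function theorem.

We need two consequences of unique continuation. For a map to $X$, read $u^{-1}(U)$ as the whole domain and $U/K$ as $X$.

\begin{lemma}\label{uc}
Consider a nonconstant component which is not an upstairs sphere.
\begin{enumerate}
\item The form $\en$ does not vanish identically on $u^{-1}(U)$.
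\item Let $O\subset u^{-1}(U)$ be an open set on which $\en\not\equiv0$. Restrict the linearized operator to variations vanishing at $\infty$, and add the variations of $J$ supported in $O$. The resulting operator is surjective.
\item An element of the kernel whose image in $T(U/K)$ vanishes on a nonempty open subset of $u^{-1}(U)$ is zero.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat vortices; for the other scales omit the connection.

(a) Otherwise the orbit $Ku$ is locally constant on the nonempty open set $u^{-1}(U)$. Each connected component of this set is then closed, so $\en\equiv0$.

(b) If $d_Au=0$ on $O$, then $F_A$ annihilates $u$ there. By freeness $F_A=0$, so $\mu(u)=0$ and $\en=0$ on $O$. Hence $d_Au\ne0$ on some open $O'\subset O$.

The range is closed. Suppose that $(\varsigma,\varsigma',\varsigma'')$ annihilates it, the three entries corresponding to the Cauchy--Riemann, moment map and gauge fixing equations. A symmetric antilinear map can send a nonzero vector to any vector \cite[Lemma 3.2.2]{MS}, and over $U$ it extends invariantly. Thus $\varsigma=0$ on $O'$. There the adjoint equation reads $d\mu^*\varsigma'\pm J\,d\mu^*\varsigma''=0$, and freeness gives $\varsigma'=\varsigma''=0$. The adjoint is of Cauchy--Riemann type, so all three entries vanish everywhere.

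(c) Let $(\xi,a)$ be the kernel element. After subtracting an infinitesimal gauge transformation, $\xi=0$ on a small disk. The first linearized equation and freeness give $a=0$ there. Identify the interior of $\Sigma$ conformally with a plane or disk centered in the small disk, and use cylindrical coordinates $(s,t)$. A further infinitesimal gauge transformation, zero near the center, makes $a=\zeta\,dt$. In a unitary trivialization the linearized equations become
\[
\partial_s(\xi,\zeta)+(i\partial_t\xi,0)=\text{terms of order zero}.
\]
The operator $i\partial_t\oplus0$ is symmetric, so the Agmon--Nirenberg lemma \cite[Section 3]{Sal} gives $(\xi,\zeta)=0$. The original element was therefore pure gauge.
\end{proof}

\section{Treed scaled vortices}\label{s3}

\subsection{Configurations}

Fix Morse--Smale pairs on $X$ and $L$, and grade critical points cohomologically. We assume that $L$ has a single critical point $x_M$ of degree zero.

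\begin{defn}
A \emph{closed vertex} is a nonconstant unmarked stable affine vortex over $\C$. A \emph{closed configuration} is a closed vertex with an outgoing tail attached at infinity.

An \emph{open configuration} is a planar rooted tree with $k\ge0$ inputs, one output, and finite edges of lengths $\ell(e)>0$. Each vertex carries a stable object with one boundary marking for each incoming edge or input. There are three scales.
\begin{enumerate}
\item In \emph{scale $0$} the vertices are stable quasidisks.
\item In \emph{scale $\infty$} they are stable disks in $X$. These have $n$ labelled interior markings in all, each with an incoming \emph{interior tail}.
\item In \emph{scale $1$} there is also a \emph{level} $c\in\R$. Let $h$ be the distance from the root vertex. Vertices with $h>c$ are stable quasidisks. Vertices with $h=c$ are stable affine vortices over $\HH$, other than a single constant component with one marking. Vertices with $h<c$ are stable disks in $X$, each of whose unlabelled interior markings is joined to a closed vertex by an \emph{interior edge} of length $c-h$.
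\end{enumerate}
Edges and tails carry paths, which lie in $L$ if attached at boundary markings and in $X$ otherwise. The paths match the vertices and converge to critical points at infinite ends.
\end{defn}

The level expresses the balanced condition of \cite{WX}. The new feature is that the vortices over $\C$ also sit at the level, and so move away from the disks which carry them. We put $c=-\infty$ in scale $0$ and $c=+\infty$ in scale $\infty$.

We also allow Morse trajectories as configurations without vertices. In scales $0$ and $\infty$ they are nonconstant and taken modulo translation. In scale $1$ they are parametrized, by the position of the level, and may be constant.

\subsection{Index and codimension}

Consider an open configuration of class $B$ with output $x_0$ and inputs $x_1,\dots,x_k$, and put $d=|x_0|-\sum|x_i|+\Mas(B)+k$. Its \emph{index} is $d-2$ in scale $0$ and $d-1$ in scale $1$. In scale $\infty$, with interior inputs $y_j$, it is $d-2-\sum(|y_j|-2)$. A closed configuration with output $y$ has index $|y|+2c_1(B)-2$.

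Call a component of scale $0$ or $\infty$ a disk or a sphere, according to its domain. By Theorem \ref{fred}, a stratum without upstairs spheres has expected dimension equal to the index minus the \emph{codimension}
\[
2\,\#\{\text{spheres}\}+\#\{\text{disks}\}-\#\{\text{vertices of scale $0$ or $\infty$}\}.
\]
In codimension zero every vertex is a single component. In codimension one, one vertex is simple and the others are single components. Such a stratum has two sides. On the \emph{gluing side} the nodes are smoothed. On the \emph{edge side} they are replaced by short edges; in a vertex at the level, the disk moves off the level and constant vortices with one special point are erased.

\subsection{Degenerations}

When edges shrink to zero or vertices reach the level, vertices merge into one stable object, with constant vortices inserted where needed. When lengths or $|c|$ tend to infinity, or tails break, the configuration breaks into \emph{pieces}.

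In scale $1$, an open piece has scale $0$, $1$ or $\infty$ according as its distance above the level tends to $+\infty$, stays bounded, or tends to $-\infty$. We insert a constant trajectory wherever the level converges to a breaking. The vortices attached to a piece of scale $\infty$ become closed pieces. Adding the index formulas gives
\begin{equation}\label{add}
\ind=\sum\ind(\text{pieces})+m .
\end{equation}
In scale $1$, the number $m$ counts the pieces of scale $0$ or $\infty$ together with the trajectories in $X$. In the other cases it counts the breakings.

The \emph{complexity} of a configuration is $2\omega(B)/\hbar_\HH+k+2n$. Suppose that all nonconstant components have energy greater than $\hbar_\HH$. Then every open configuration with a vertex has complexity at least $2$. So cutting a finite edge in $L$ produces two configurations whose complexities are each smaller by at least $1$. In particular the complexity bounds the number of vertices.

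\section{Perturbations}\label{s4}

\subsection{Windows}

Fix a \emph{model} $(\Sigma,\sigma)\ne(\C,0)$. Consider a component of type $(\Sigma',\sigma')$ with $\sigma'\in\{\sigma,1\}$ and $\Sigma'\in\{\Sigma,\HH\}$. A \emph{placement} of the model on it is a map $\varphi(z)=az+b$ in $G(\Sigma,\sigma)$, with $\operatorname{Im}b>0$ if $\Sigma'\neq\Sigma$. Its \emph{defect} $\eta(\varphi)$ is the sum of those of the following terms which apply:
\[
\frac{|a|}{\operatorname{Im}b}\ \text{ if }\Sigma'\ne\Sigma,\qquad
|a|\ \text{ if }(\sigma,\sigma')=(0,1),\qquad
\frac1{|a|}\ \text{ if }(\sigma,\sigma')=(\infty,1).
\]

An \emph{interior special point} $p$ is an interior node, or the end of an interior edge or tail. Its \emph{mass} $m(p)$ is the energy of everything beyond $p$, plus $2\hbar_\C$ for each interior tail at or beyond $p$. For invariant $f\in C_c^\infty(\Int\Sigma\times V)$ and for $g\in C_c^\infty(\Int\Sigma)$ define the \emph{ordinary} and \emph{augmented moments}
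\[
\langle f,\varphi\rangle=\int f(\varphi^{-1}z,u(z))\,\en,\qquad
\langle g,\varphi\rangle^+=\int g(\varphi^{-1}z)\,\en+\sum_pm(p)\,g(\varphi^{-1}p).
\]
Moments and defects are unchanged if the component and the placement are reparametrized together. They are smooth functions of $\varphi$ and of the point of the Banach manifold. Indeed $\en$ is at most quadratic in first derivatives, and derivatives in $\varphi$ fall on the test function.

\begin{defn}\label{window}
A \emph{window} consists of a model, a compact set $Q\subset\Int\Sigma$, numbers $r,\epsilon>0$, and finitely many moments with prescribed central values. The ordinary moments are supported in $\Int Q$, and $\dim G(\Sigma,\sigma)$ of them are called \emph{normalizing}.

A \emph{hit} is a placement with $\eta\le\epsilon$, whose normalizing moments equal their central values, and whose other moments are within $\epsilon$ of theirs. Its \emph{support} is $\varphi(Q)$. We require the following of every hit on every configuration.
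\begin{itemize}
\item[(W1)] The support has energy greater than $\hbar_\Sigma$, and $\en\not\equiv0$ on $\varphi(\Int Q)\cap u^{-1}(U)$.
\item[(W2)] For $z\in Q$, the disk $\varphi(B_{2r}(z))$ lies in the interior. The energy in $\varphi(B_r(z))$ plus the masses of the special points in it is less than $\hbar_\C$. Both facts follow from the bounds on $\eta$ and on the augmented moments alone.
\item[(W3)] The derivative of the normalizing moments in $\varphi$ is invertible. There is no other hit $\varphi g$ with $g$ in a fixed neighborhood of the identity.
\end{itemize}
\end{defn}

Let $\zeta\ge0$ be a smooth function which is positive exactly on $(-1,1)$. Put
\[
\chi(\varphi)=\zeta\Big(\frac{\eta}{\epsilon}\Big)\prod_{\text{moments}}\zeta\Big(\frac{\text{moment}-\text{central value}}{\epsilon}\Big).
\]
A hit is \emph{active} if $\chi>0$.

\begin{lemma}\label{exist}
Let $\alpha$ be a component of a configuration, with type $(\Sigma,\sigma)\ne(\C,0)$ and energy greater than $\hbar_\Sigma$. Let $Q_0$ be a compact set of interior nonspecial points. Then there is a window with $Q_0\subset\Int Q$ for which the identity is an active hit on $\alpha$.
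\end{lemma}

\begin{proof}
We first find normalizing moments. Suppose that a nonzero $\xi\in\operatorname{Lie}G(\Sigma,\sigma)$ annihilates the derivatives at the identity of all ordinary moments supported away from the special points. As $\en$ is smooth, cutting off near these points removes the restriction on supports. So the push-forward of $\en$ to the graph of $u$ in $\Sigma\times V/K$ is invariant under the flow of $\xi$.

This measure is finite, nonzero and without atoms, so the flow consists of rotations. That is possible only for a sphere in $X$. Invariance of the support then makes $u$ constant along the circle through any point where $du\ne0$, which is absurd for a holomorphic map. Hence some $\dim G(\Sigma,\sigma)$ moments supported away from the special points have invertible derivative. Call them normalizing, and add the moments which express their first derivatives in $\varphi$.

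Add two more test functions supported away from the special points. The first is nonnegative, is supported over $U$, and has positive moment; it exists by Lemma \ref{uc}(a). The second has values in $[0,1]$ and moment greater than $\hbar_\Sigma$. Choose $Q$, disjoint from the special points, with all these supports and $Q_0$ in its interior.

Choose $r$ so that the disks $B_{4r}(z)$, $z\in Q$, are interior, contain no special point, and have energy less than $\hbar_\C$. Cover $Q$ by finitely many disks $B_r(z_j)$ with $z_j\in Q$. Add the augmented moments of bump functions which equal $1$ on $B_{2r}(z_j)$ and are supported in $B_{3r}(z_j)$.

Take as central values the values at the identity. For small $\epsilon$ all the strict inequalities persist, which gives (W1) and (W2). The derivative of the normalizing moments is then uniformly invertible. Their second derivatives are bounded in terms of the energy in $\varphi(Q)$, which (W2) bounds. This gives (W3).
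\end{proof}

Write $Q^\sharp$ for the $r/2$-neighborhood of $Q$.

\begin{lemma}\label{sep}
\begin{enumerate}
\item Let $\varphi,\varphi'$ be hits of two windows on one component, and suppose that $\varphi(Q^\sharp)$ meets $\varphi'(Q'^\sharp)$. Then $\varphi^{-1}\varphi'$ lies in a compact set of affine maps which depends only on the windows.
\item The number of hits of a window on a configuration is bounded in terms of the window and the energy.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) It suffices to bound the ratio of the dilation factors. If $|a'|/|a|$ is very small, then $\varphi'(Q')\subset\varphi(B_r(z))$ for some $z\in Q$. If the model of $\varphi'$ has domain $\C$, this contradicts (W1) and (W2). If it has domain $\HH$, then $\varphi'(Q')$ is within $O(|a'|)$ of the boundary, whereas $\varphi(B_r(z))$ is at distance at least $r|a|$ from it. The other inequality follows by symmetry.

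(b) By (W1) a maximal family of hits with disjoint supports has boundedly many members. By (a) and (W3), the support of each member meets the supports of boundedly many hits.
\end{proof}

\subsection{Subconfigurations}

A connected set $S$ of vertices becomes a configuration when the adjacent edges are regarded as tails. Let $\ell(S)$ be the total length of its finite edges in $L$, and $h_S$ the height of its root. Fix smooth functions $\beta,\gamma:\R\to[0,1]$ such that $\beta>0$ exactly on $(-\infty,1)$, $\gamma=0$ on $(-\infty,2]$, and $\gamma=1$ on $[3,\infty)$. We use five \emph{kinds} of subconfiguration, each with a size $\lambda$ and a factor $\nu$.

\begin{center}
\begin{tabular}{l|p{5.1cm}|l|l}
kind & vertices of $S$ & $\lambda(S)$ & $\nu(S)$\\ \hline
classical & zero energy, no interior markings & $\ell(S)$ & $1$\\
closed & one closed vertex & $0$ & $1$\\
$0$ & stable quasidisks & $\ell(S)$ & $\gamma(h_S-c)$\\
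$\infty$ & stable disks in $X$ & $\ell(S)$ & $\gamma(c-h_S-\ell(S))$\\
$1$ & open vertices of a configuration of scale $1$, with all closed vertices joined to them & $\ell(S)+\sqrt{1+(c-h_S)^2}$ & $1$
\end{tabular}
\end{center}

One set may be of several kinds. In each case $\lambda(S)$ bounds the length of every edge inside $S$, including interior edges. For $R>0$ put
\begin{equation}\label{rho}
\rho(S)=\beta(\lambda(S)-R)\;\nu(S)\prod_e\gamma(\ell(e)-\lambda(S)),
\end{equation}
where $e$ runs over the finite edges with exactly one end in $S$.

\subsection{Systems of perturbations}

A \emph{coefficient} for a window is a pair of smooth maps $y:\Sigma\to\mathcal Y$ and $\bar y:\Sigma\to\mathcal Y_X$ vanishing outside $Q$. Its \emph{value} along a hit $\varphi$ is the composition with $\varphi^{-1}$ of
\[
y\ \text{ if }\sigma\ne\infty,\qquad
\bar y\ \text{ if }\sigma=\sigma'=\infty,\qquad
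\iota\bar y+e^{-|a|}y\ \text{ if }(\sigma,\sigma')=(\infty,1).
\]
The last expression becomes split as $|a|\to\infty$, but allows all of $\mathcal Y$ for finite $a$.

\begin{defn}
A \emph{term} consists of
\begin{enumerate}
\item a kind, a triple $(B,k,n)$, and a number $R$;
\item finitely many windows, none if the kind is classical;
\item for each window, a list of $N$ coefficients, where $N$ is the bound of Lemma \ref{sep}(b) for the energy $\omega(B)$;
\item time-dependent vector fields $Z_1,\dots,Z_k$ on $L$ and $Z_1',\dots,Z_n'$ on $X$, supported in the time interval $(0,1)$.
\end{enumerate}
A subconfiguration $S$ is \emph{in range} of the term if it has this kind and triple, $\lambda(S)\le R+1$, and every argument of $\gamma$ in \eqref{rho} and in $\nu(S)$ is at least $2$. A \emph{system} is a set of terms, with finitely many below any given complexity.
\end{defn}

A \emph{branch} of a system at a configuration makes the following choices, for each term and each $S$ in its range. It labels the hits of each window on $S$ injectively by $1,\dots,N$, and it orders the interior tails of $S$. Masses, and hence hits, are computed in $S$.

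A branch determines equations. On a component the almost complex structure is $J_V\exp Y$ or $J_X\exp Y$, where
\begin{equation}\label{Y}
Y=\sum_{\text{terms}}\ \sum_S\ \sum_{\text{hits }\varphi}\rho(S)\,\chi(\varphi)\cdot(\text{value along $\varphi$ of the coefficient with its label}).
\end{equation}
Paths follow the negative gradient flow. To this we add $\rho(S)Z_i$ on the last unit of length of the $i$-th input of each $S$, and $\rho(S)Z_j'$ on that of its $j$-th interior tail.

All branches have equal weight, with total weight $1$. A uniformly distributed injection restricts to a uniformly distributed injection on any subset. So the weighted family of equations is unchanged if we omit, or add, hits with $\chi=0$ or subconfigurations with $\rho=0$.

\section{Moduli spaces}\label{s5}

\subsection{Solutions}

A \emph{solution} is a configuration together with a branch whose equations it satisfies.

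\begin{lemma}\label{spec}
\begin{enumerate}
\item In a solution, each nonconstant component with domain $\Sigma$ has energy greater than $\hbar_\Sigma$. The sets $\varphi(Q^\sharp)$ avoid the boundary and all special points. Upstairs spheres are $J_V$-holomorphic.
\item Suppose that the class of every term is a sum of classes of unperturbed components. Then so is the class of every solution. In scale $0$ the same holds with components of scale $0$ only.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) A component is unperturbed or carries a hit, so the energy bound follows from (W1). By stability every interior special point then has mass greater than $\hbar_\C$, and (W2) applies. Upstairs spheres carry no placements.

(b) Two subconfigurations $S,S'$ in range of terms are nested or disjoint. Otherwise some edge $e$ leaving $S$ lies inside $S'$, and some edge $e'$ leaving $S'$ lies inside $S$. This gives $\ell(e)>\lambda(S)\ge\ell(e')>\lambda(S')\ge\ell(e)$, a contradiction. So the class of a solution is the sum of the classes of the maximal such subconfigurations and of the remaining components, which are unperturbed.
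\end{proof}

Our systems will satisfy the hypothesis of (b). By Theorem \ref{cpt}, all energies of solutions then lie in one discrete submonoid of $\R_{\ge0}$.

\subsection{Convergence and compactness}

We say that hits $\varphi_i$ converge to a placement $\varphi$ on a component $\alpha$ of a Gromov limit if $\psi_{i,\alpha}^{-1}\varphi_i\to\varphi$.

\begin{prop}\label{conv}
Let $v_i$ be solutions of bounded complexity, for systems which differ only in their coefficients and vector fields, and suppose that these converge. Then a subsequence converges to a possibly broken configuration, each piece of which is a solution for the limit system.

Moreover, let $S_i\subset v_i$ be in range of a term and converge to $S$. Every sequence of hits on $S_i$ has a subsequence converging to a hit on $S$. Every active hit on $S$ is the limit of a unique sequence of hits. In both cases $\chi$ converges.
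\end{prop}

\begin{proof}
By Lemma \ref{sep}(b) we may assume that the trees, the subconfigurations in range, the numbers of hits and their labels are independent of $i$. We may also assume that all lengths and all numbers $\rho\chi$ converge. Finally, for two sequences of hits on one component we may assume that $\varphi_i^{-1}\varphi_i'$ either converges or leaves every compact set. In the first case call them equivalent.

For each equivalence class add two auxiliary markings. Put them at fixed points of the coordinate $\varphi_i$, inside one of the sets $\varphi_i(Q^\sharp)$ of the class but outside all its supports. Add further markings outside the supports if needed for stability. Pass to a subsequence whose marked domains converge.

Each class now converges to placements on one component of the limit domain. These are allowed placements, because the defects are bounded. By Lemmas \ref{sep}(a) and \ref{spec}(a), their supports stay away from the nodes and the boundary. So \eqref{Y} converges smoothly and vanishes near the nodes and the boundary, and Theorem \ref{cpt} applies to each vertex. The paths converge to broken paths.

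Defects converge, and so do augmented moments by \eqref{weak}. Hence the limit placements satisfy (W2). We show that they are hits by induction from the leaves towards the root. Suppose this is known beyond a component $\alpha$. Then every interior special point of $\alpha$ has mass greater than $\hbar_\C$, unless it comes only from auxiliary markings. So none lies in the support of a limit placement on $\alpha$. By \eqref{weak} and uniform convergence the ordinary moments converge too, and the placement is a hit. By (W1) its component is nonconstant, so it survives when we forget the auxiliary markings.

Conversely, let $\varphi$ be an active hit on $S$. The moments of $\psi_{i,\alpha}\varphi g$ converge, with all derivatives in $g$ near the identity, to those of $\varphi g$. By (W3) and the implicit function theorem there is a unique normalized placement near $\psi_{i,\alpha}\varphi$. It is an active hit for large $i$.

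It remains to compare the factors $\rho$. If $S_i$ is not contained in one piece, then $\lambda(S_i)\to\infty$. The same holds if $S_i$ has kind $1$ and moves infinitely far from the level. In these cases $\rho(S_i)=0$ for large $i$. It also vanishes if an edge leaving $S_i$ shrinks to zero, or if $S_i$ has kind $0$ or $\infty$ and reaches the level. In all other cases the factors belonging to breaking edges or to a distant level eventually equal $1$, and $\rho(S_i)$ converges to the value of $\rho(S)$ in its piece. So each piece satisfies its own equations.
\end{proof}

Every hit of a solution $v$ continues to a normalized placement on nearby configurations, and $\chi$ vanishes where the continuation is no longer a hit. By the proposition, nearby solutions have no other hits. Thus each branch at $v$ extends to a neighborhood, and these extensions describe the weighted moduli space near $v$.

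On each stratum a branch is a smooth Fredholm section. Its linearization differs from that for fixed $Y$ by an operator of finite rank. To divide by reparametrizations we fix normalizing moments on nonconstant components, and special points on constant ones. Nontrivial automorphisms occur only in the presence of spheres.

\section{Transversality and orientation}\label{s6}

\subsection{Regularity and true boundaries}

The \emph{reduction} of a solution is obtained by deleting its maximal trees of upstairs spheres and keeping their attaching points as free markings with the same masses. The perturbation depends on such a tree only through its class and attaching point. So the reduction solves a Fredholm problem of its own. We call the solution \emph{regular} if this problem has surjective linearization. A system is \emph{regular} if all unbroken solutions of index at most $1$ are regular.

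\begin{lemma}\label{ends}
\begin{enumerate}
\item A regular solution of index at most $1$ has no spheres, and its codimension is at most its index.
\item Let solutions $v_i$ of index at most $1$ converge to a broken solution. Suppose that each piece of index at most $1$ is regular. Then the $v_i$ have index $1$, all pieces have index $0$, and $m=1$ in \eqref{add}.
\item Each broken solution as in the conclusion of (b) is, in each of its branches, the end of exactly one arc of solutions. These solutions are regular near the end. The weight is the product of the weights of the pieces.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By (H3) and Lemma \ref{spec}(a), deleting a tree of upstairs spheres lowers the index by at least $4$, and the new marking raises it by $2$. A regular reduction has nonnegative expected dimension, so there is no such tree. The rest follows from the codimension formula.

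(b) By (a) no piece has negative index. Now use \eqref{add}.

(c) By the last paragraph of the proof of Proposition \ref{conv}, near the broken solution the perturbation on each piece is exactly the one it has by itself. In particular the branches form a product. After truncating the tails at which they are joined, the pieces move in finite-dimensional manifolds. Their evaluation maps are transverse to the relevant stable and unstable manifolds. Since $m=1$, the lengths of the long edges are determined by one parameter. The assertion is therefore the gluing of gradient trajectories \cite{Sch}, \cite[Lemma 6.14]{WX}.
\end{proof}

\subsection{The inductive construction}

\begin{thm}\label{trans}
There is a regular system satisfying the hypothesis of Lemma \ref{spec}(b). Its closed terms can be chosen independently of $L$.
\end{thm}

\begin{proof}
We choose the closed terms first, one class at a time; they do not involve $L$. Next we choose the classical terms by induction on $k$, treating the configurations of zero energy without interior tails in all three scales together. Then we treat the remaining configurations of scale $0$, of scale $\infty$, and of scale $1$, in that order, using terms of the corresponding kind. Within each scale we induct on the integer part of the complexity.

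At each stage only finitely many triples have solutions, by Proposition \ref{conv}. A new term for one of them affects neither the others nor any moduli space treated earlier. We add a term only when its triple has solutions, which preserves the hypothesis of Lemma \ref{spec}(b). So fix one triple, and consider only its solutions of index at most $1$.

\emph{Step 1: large configurations.} There is an $R$ such that all solutions with $\lambda\ge R$ are regular. Otherwise a sequence of irregular solutions with $\lambda\to\infty$ converges to a broken solution. Its pieces have been treated already, and Lemma \ref{ends}(b),(c) gives a contradiction. New terms will use this $R$, so they vanish to infinite order where $\lambda\ge R+1$.

Let $\mathcal S$ be the set of solutions with $\lambda\le R+1$, and suppose that it is nonempty. Let $s(v)$ be the total energy of the upstairs spheres of $v$. This function is upper semicontinuous. It takes values in a finite set which does not depend on the perturbation, because these spheres are $J_V$-holomorphic. Let $s_0$ be its maximum on $\mathcal S$.

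\emph{Step 2: choice of windows.} Say that a set of new windows \emph{covers} $v$ if
\begin{itemize}
\item every nonconstant component of $v$ other than an upstairs sphere carries an active new hit; and
\item the support of every hit of an old term, on a subconfiguration in its range, lies in the interior of the support of an active new hit.
\end{itemize}
New hits are computed on the whole of $v$. By Lemmas \ref{exist} and \ref{spec}(a), each solution is covered by finitely many windows.

Suppose that $v_i\to v$ with $s(v_i)=s(v)$, and that $v$ is covered. No upstairs sphere bubbles off from the other components of $v_i$. So each of those which is nonconstant degenerates to a tree containing a nonconstant component that is not an upstairs sphere. By Proposition \ref{conv}, active new hits persist and old hits converge to old hits. Hence $v_i$ is covered for large $i$.

The set $\{v\in\mathcal S: s(v)=s_0\}$ is a countable union of separable metric spaces, so countably many windows cover it. It is sequentially compact, up to trajectories breaking off the tails, which do not affect covering. So finitely many windows suffice. In the classical case there are no nonconstant components, and we need no windows.

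Form a new term with these windows. Take its coefficients and vector fields in a separable Banach space of smooth data which is dense in the $C^\infty$ topology, such as a Floer $C^\varepsilon$ space. If they are small enough, then every new solution with $\lambda\le R+1$ and $s\ge s_0$ has $s=s_0$ and is covered. Otherwise let them tend to zero and apply Proposition \ref{conv}. The limit lies in $\mathcal S$ and has $s=s_0$, which contradicts the openness just proved.

\emph{Step 3: the universal moduli space.} Consider the reduction of a covered solution with $\lambda<R+1$. Here the new term has $\rho>0$. We claim that the linearization, including the variations of the new term, is surjective. We keep all lengths, the level and the special points fixed.

Distinct hits of a window have distinct labels. So the new coefficients vary $Y$ independently on the support of each active new hit, through a dense set of all variations supported there. The finite rank part of the linearization comes from varying the hits and the factors $\chi$. It is a sum of variations of $Y$ supported in the supports of old hits and of active new hits. By the covering condition, its image lies in the closure of the image of the new coefficients. A functional annihilating the latter therefore annihilates the finite rank part. Since the ranges are closed, we may discard that part.

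Now we show by induction from the leaves that the linearized equations on any subtree can be solved with arbitrary right hand side and arbitrary value at the outgoing end.
\begin{itemize}
\item For an input or an interior tail, vary its own vector field.
\item For a nonconstant component, use (W1) and Lemma \ref{uc}(b). Then choose the values of the incoming subtrees to meet the matching conditions.
\item For a constant component, use its regularity and the constant solutions, and match in the same way.
\item For a finite edge, solve the linear differential equation backwards.
\end{itemize}
Finally, the linearized operator on the outgoing half line is surjective. This proves the claim.

\emph{Step 4: conclusion.} There are countably many strata and local branches. By the Sard--Smale theorem, for generic small data all solutions with $\lambda<R+1$ and $s\ge s_0$ are regular. If $s_0=0$ we are done. If $s_0>0$, then Lemma \ref{ends}(a) shows that no such solution exists, so the maximum of $s$ has dropped. We repeat Steps 2 and 3 with a further term. The process stops because $s$ has finitely many possible values.
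\end{proof}

\subsection{Orientations and fake boundaries}

Fix a regular system. Operators of finite rank do not affect determinant lines, so we orient each branch as in \cite[Sections 3.4 and 6.6]{WX}. The domains of scale $1$ are oriented as the product of the level with the domains of scale $0$; for a vertex at the level, dilation replaces height. Closed vertices have the complex orientation.

\begin{lemma}\label{fake}
Let $x$ be a solution of index $1$ and codimension $1$. In each of its branches, the signed numbers of ends at $x$ on the edge side and on the gluing side add up to zero.
\end{lemma}

On the gluing side, the signed number of ends means the signed number of solutions near $x$ whose gluing parameter equals a small regular value.

\begin{proof}
On the edge side the equations extend smoothly to length zero, and the implicit function theorem gives one arc. On the gluing side we reduce to Theorem \ref{glue}, by deforming the conditions on moments to conditions at points.

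Add auxiliary markings in $u^{-1}(U)$, outside all supports, so that the domain of $x$ is stable. On nearby configurations fix their positions by normalizing moments, or by the special points on constant components. Let $t\ge0$ be the gluing parameter of the marked domain. Let $\theta$ be the finite list consisting of its other moduli, the lengths, the level, the continued hits, and the numbers $\rho\chi$. We regard the entries of $\theta$ as independent variables. Then $(t,\theta)$ determines an almost complex structure as in Theorem \ref{glue}.

Let $\mathcal N$ be the space, near $x$, of all $(t,\theta)$ together with solutions of the resulting equations on the vertices. Let $\mathcal N_0$ be its part with $t=0$. Our moduli space is the zero set of a map $F:\mathcal N\to\R^d$. This map expresses the matching along edges and tails, the normalizations, and the definitions of the numbers $\rho\chi$. It is smooth on both strata, and continuous by \eqref{weak}. Regularity of $x$ says that $\mathcal N_0$ is a $d$-manifold near $x$ and that $dF_x$ is invertible on $T_x\mathcal N_0$.

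By Lemma \ref{uc}(c), if we use enough markings then $\theta$ and the values at the markings define an immersion of $\mathcal N_0$ at $x$. So there is a smooth function $F'$ of these quantities with $F'(x)=0$ and $dF'_x=dF_x$ on $T_x\mathcal N_0$. Put $F_\tau=(1-\tau)F+\tau F'$ for $\tau\in[0,1]$.

Choose a compact neighborhood of $x$ in $\mathcal N$ in which $x$ is the only zero of any $F_\tau$ on $\mathcal N_0$. By continuity, the zeros of $F_\tau$ in this neighborhood tend to $x$ as $t\to0$, uniformly in $\tau$. For fixed small $t>0$ they therefore avoid its frontier. So we have a homotopy of oriented Fredholm problems of index zero with compact zero set, and the signed count is independent of $\tau$. For $\tau=1$ it is given by Theorem \ref{glue}.
\end{proof}

\begin{prop}\label{count}
There are finitely many solutions of index $0$ and bounded complexity. For each moduli space of index $1$, the signed weighted number of the broken solutions in Lemma \ref{ends}(b) is zero.
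\end{prop}

\begin{proof}
Solutions of index $0$ are isolated in each branch. They form a compact set by Proposition \ref{conv} and Lemma \ref{ends}. The same holds for solutions of index $1$ and codimension $1$.

In index $1$, remove small neighborhoods of the latter and of the broken solutions, cutting at regular values of the gluing parameters and lengths. What remains is compact, and is locally a finite union of oriented arcs with rational weights. The weighted number of its boundary points is zero, by Stokes' theorem and a partition of unity; compare \cite[Section 5]{Sal}. The contributions of the solutions of codimension $1$ cancel by Lemma \ref{fake}. The others are given by Lemma \ref{ends}(c).
\end{proof}

\section{Fukaya algebras}\label{s7}

For a moduli space $\mathcal M$ of index $0$, let $\#\mathcal M\in\mathbb Q$ be the signed weighted number of its solutions.

\subsection{The bulk cocycle}

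Using closed configurations, define
\[
\cc=\sum_{B,\,y}q^{\omega(B)}\,\#\mathcal M(B;y)\;y\ \in\ CM^*(X;\Lambda_+).
\]
Only critical points with $|y|=2-2c_1(B)$ occur, so $\cc$ is even and its insertions produce no signs. In a closed moduli space only the tail can break. So Proposition \ref{count} says that $\cc$ is a cocycle. It does not depend on $L$, by Theorem \ref{trans}.

\subsection{The two algebras}

For open configurations consider the sums
\[
\sum_{B,\,x_0}(-1)^{\sum_i i|x_i|}\,q^{\omega(B)}\operatorname{hol}(\partial B)\,\#\mathcal M(B;y_1,\dots,y_n;x_1,\dots,x_k;x_0)\;x_0 ,
\]
where $\operatorname{hol}$ is the holonomy of the local system. Configurations without vertices are included. In scale $0$ these sums define $m^0_k(x_1,\dots,x_k)$, and in scale $1$ they define $\kappa_k(x_1,\dots,x_k)$.

In scale $\infty$ they define $\mathfrak q_{n,k}(y_1,\dots,y_n;x_1,\dots,x_k)$. These operations count only curves and trajectories in $X$. They are symmetric in even inputs $y_j$, because we average over the orderings of interior tails. Put
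\[
m_k^\cc(x_1,\dots,x_k)=\sum_{n\ge0}\frac1{n!}\,\mathfrak q_{n,k}(\cc,\dots,\cc;x_1,\dots,x_k).
\]
All these sums converge, by Proposition \ref{count} and because $\cc$ has positive valuation.

\begin{thm}
The operations $m^0$ and $m^\cc$ define curved $A_\infty$ algebras $\Fuk^0(L)$ and $\Fuk(L;\cc)$.
\end{thm}

\begin{proof}
In scale $0$ the broken solutions of Proposition \ref{count} have two pieces, and weights multiply. Their total count is the left side of the $A_\infty$ relation. The signs depend only on the orientation conventions, and are those of \cite[Theorem 7.6]{WX}.

In scale $\infty$ a trajectory may also break off an interior tail. These terms cancel because $\cc$ is a cocycle. In the other terms the $n$ labels are distributed between two pieces in $n!/(n_1!\,n_2!)$ ways. After division by $n!$ we obtain the relation for $m^\cc$.
\end{proof}

\subsection{The open quantum Kirwan map}

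\begin{thm}\label{morphism}
The maps $\kappa_k$ form an $A_\infty$ morphism $\Fuk^0(L)\to\Fuk(L;\cc)$ which is the identity modulo $\Lambda_+$.
\end{thm}

\begin{proof}
Apply Proposition \ref{count} in scale $1$. An interior edge can break only if its disk lies in a piece of scale $\infty$. Since $m=1$, there are two possibilities.

In the first, one piece of scale $0$ is attached to an input of one piece of scale $1$. In the second, the root piece has scale $\infty$. Its $r\ge0$ inputs carry pieces of scale $1$, and its $n\ge0$ interior tails carry closed pieces. These tails are unlabelled and the disks have no automorphisms, so each such solution corresponds to exactly $n!$ labelled ones. Summing over the closed pieces inserts $\cc$ at each tail. Hence
\[
\sum\pm\,\kappa(x_1,\dots,m^0(x_{i+1},\dots,x_j),\dots,x_k)
=\sum_{r\ge0}\ \sum m^\cc_r\big(\kappa(x_1,\dots),\dots,\kappa(\dots,x_k)\big),
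\]
with the signs of \cite[Theorem 7.9]{WX}. This is the equation of an $A_\infty$ morphism.

Now consider a solution of scale $1$, index $0$ and zero energy. Only classical terms act on it, and these depend only on the underlying metric tree. Suppose that it has a vertex. If no vertex is at the level, we can move the level. Otherwise some vertex is a constant vortex with at least two markings, and we can dilate the markings. In both cases the solution is not isolated, contrary to regularity. So it is a parametrized Morse trajectory of index $0$, hence constant. The constant trajectories contribute the identity to $\kappa_1$.
\end{proof}

Together with Proposition \ref{units} below, this proves Theorem \ref{main}.

\appendix

\section{Strict units}

We obtain the units algebraically, so that the perturbations need not be compatible with forgetful maps.

By Theorem \ref{morphism}, both algebras reduce modulo $\Lambda_+$ to the same Morse $A_\infty$ structure $\bar m$ on $A=CM^*(L;\C)$. It induces the cup product, so $x_M$ is a cohomological unit. By \cite[Theorem 3.7]{LM}, $\bar m$ extends to a structure $\bar m^+$ on $A^+=A\oplus\C\mathbf e\oplus\C\mathbf p$ with strict unit $\mathbf e$ and $\bar m_1^+(\mathbf p)=\mathbf e-x_M$. Fix such an extension. A Hochschild cochain of $A^+$ is \emph{normalized} if it vanishes whenever one argument is $\mathbf e$.

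\begin{prop}\label{units}
Each of $m^0$ and $m^\cc$ extends to a strictly unital curved structure on $A^+\otimes\Lambda_0$ which reduces to $\bar m^+$. The extension is unique up to a strictly unital isomorphism restricting to the identity of $A\otimes\Lambda_0$. The morphism $\kappa$ extends to a strictly unital morphism between the extensions, equal to the identity modulo $\Lambda_+$.
\end{prop}

\begin{proof}
Let $\mathfrak n$ be the kernel of the surjection from the normalized Hochschild complex of $A^+$ to $C^*(A,A^+)$. Normalized cochains are quasi-isomorphic to all cochains \cite[Theorem 4.4]{Laz}. The restriction $C^*(A^+,A^+)\to C^*(A,A^+)$ is a quasi-isomorphism on the graded pieces of the complete length filtration, because $A\subset A^+$ is one. Hence $\mathfrak n$ is acyclic.

Let $m$ be either structure. Its exponents lie in a discrete monoid, by Lemma \ref{spec}(b); we include in it the exponents of the holonomies. Extend $m-\bar m$ by zero on tensors containing $\mathbf e$ or $\mathbf p$, and add $\bar m^+$. The failure of the $A_\infty$ relation has coefficients in $\mathfrak n$, and its leading coefficient is a cocycle. Subtracting a primitive in $\mathfrak n$ raises the order of the failure. Iteration gives an extension.

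The leading coefficient of the difference of two extensions is likewise a cocycle in $\mathfrak n$. It is removed by a formal diffeomorphism $\mathrm{id}+q^Eh$ with $h\in\mathfrak n$. Iteration gives uniqueness.

Finally, extend $\kappa-\mathrm{id}$ by zero and add the identity of $A^+$. The resulting formal diffeomorphism $\kappa^+$ is the exponential of a normalized cochain of positive valuation. Normalized cochains form a differential graded Lie subalgebra. So $\kappa^+$ carries an extension of $m^0$ to a strictly unital structure. This structure restricts to $m^\cc$ on $A\otimes\Lambda_0$, by Theorem \ref{morphism}. By uniqueness we can compose with an isomorphism to any prescribed extension of $m^\cc$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corMC}]
A strictly unital morphism equal to the identity modulo $\Lambda_+$ preserves weakly bounding cochains and their potentials, and induces isomorphisms of the deformed complexes \cite[Proposition 7.4, Lemma 7.5]{WX}. Apply this to $\kappa^+$ and to its inverse.
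\end{proof}

\begin{proof}[Proof of Corollary \ref{corP}]
Maslov indices are even, since $L$ is oriented. By (H3) and Lemma \ref{spec}(b), every solution of scale $0$ and positive energy has Maslov index at least $2$. Give a class $B$ the additional weight $T^{\Mas(B)/2}$, where $|T|=2$. Then $m^0_k$ has degree $2-k$, and $m^0-\bar m$ is divisible by $T$. The complex $\mathfrak n$ is acyclic in each degree, so we can choose an extension $m^+$ with the same two properties.

All generators of $A^+$ have degree at least $-1$. It follows that $m_0^+=WTx_M$ for some $W\in\Lambda_+$, that $m_1^+(\mathbf p)=\mathbf e-x_M$, and that $m_k^+(\mathbf p,\dots,\mathbf p)=0$ for $k\ge2$. Setting $T=1$, we see that $W\mathbf p$ is a weakly bounding cochain with potential $W$. Now apply Corollary \ref{corMC}.
\end{proof}

\end{document}
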